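\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\qed}{\hfill\ensuremath{\square}\medskip}
\numberwithin{equation}{section}

\title{Dirac points and interface modes in honeycomb photonic materials of arbitrary contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
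The theory of interface modes in honeycomb structures rests on three spectral hypotheses: a nondegenerate Dirac point, the no-fold condition, and the opening of a gap under a symmetry-breaking perturbation. This work establishes them without a small or large parameter and without a genericity assumption. For every time-reversal symmetric honeycomb structure with bounded measurable coefficients, we prove that the lowest symmetry-induced degeneracy at a corner of the Brillouin zone has nonzero Dirac velocity. It is a Dirac point unless it coincides with the eigenvalue of a rotation-invariant mode, and in that case the bands still separate linearly. For structures with mirror symmetry, we prove that the no-fold condition for the zigzag interface holds whenever the Dirac point joins the first two bands, and that every sublattice perturbation of one sign opens a gap. The Dirac point is shown to join the first two bands for an explicit class of monotone media. In particular, honeycomb arrays of dielectric rods and triangular arrays of holes, of any radius and any contrast, have TM Dirac points from which interface modes bifurcate. The main step is that the zeros of the lowest Bloch waves have a fixed orientation, which we derive from Foster's identity for electrical networks.
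\end{abstract}

\section{Introduction}

Topological photonic materials guide light along the interface between two media, at frequencies where neither medium supports propagation \cite{HR,Ozawa}. In two dimensions, most designs start from a honeycomb structure. Two of its bands touch conically at a Dirac point, a perturbation separates the cones, and an interface mode appears where the perturbation changes sign.

A mathematical justification of this mechanism requires three facts about the unperturbed structure. The first is the existence of the Dirac point. Symmetry forces degenerate eigenvalues at the corners of the Brillouin zone, but it does not bound their multiplicity, and it does not prevent the slope of the cone, called the Dirac velocity, from vanishing. The second is the no-fold condition, which says that no other Bloch wave has the same frequency and the same momentum along the interface. It is a global property of the band structure. The third is that the perturbation separates the cones at first order. In one dimension, Lin and Zhang \cite{LZ} treat the corresponding questions for arbitrary periodic backgrounds by transfer matrices and oscillation theory. In particular, every band crossing is a Dirac point. These tools are not available in the plane.

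In this paper we develop a substitute for them, which applies to the lowest Bloch modes of the operator
\begin{equation}\label{eq-L}
\Lo\psi=\frac{1}{\varepsilon(x)}\Big(-\nabla\cdot A(x)\nabla\psi+V(x)\psi\Big),\qquad x\in\R^2 .
\end{equation}
The coefficients are real, periodic, bounded and measurable. The function $\varepsilon$ and the symmetric matrix $A$ are uniformly positive. The case $A=Id$, $V=0$ describes TM waves in a dielectric of permittivity $\varepsilon$, the case $\varepsilon=1$, $V=0$ describes TE waves, and the case $A=Id$, $\varepsilon=1$ is the Schr\"odinger operator. We obtain the following results.
\begin{enumerate}
\item[(1)] For \emph{every} honeycomb structure, the lowest pair of modes that is degenerate by symmetry has positive Dirac velocity. The pair forms a Dirac point unless a rotation-invariant mode has the same eigenvalue, as happens in a homogeneous medium (Theorem \ref{thm-dirac}). The velocity has a positive lower bound that depends only on the bounds for the coefficients (Corollary \ref{cor-uniform}).
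\item[(2)] For every mirror-symmetric honeycomb structure whose Dirac point joins the first two bands, the no-fold condition holds for the zigzag interface (Theorem \ref{thm-nofold}).
\item[(3)] If $A=Id$ and the medium is monotone in the sense of Definition \ref{def-monotone}, then the first two bands do meet at a Dirac point (Theorem \ref{thm-order}). This class contains circular rods and holes of any radius and contrast, and the honeycomb optical lattice of any depth.
\item[(4)] For the structures in (2) and (3), every small sublattice perturbation of one sign generates interface modes (Theorem \ref{thm-interface}).
\end{enumerate}
These results concern the lowest degeneracy only. For TE waves, we do not decide which two bands it joins. The existence of interface modes is perturbative in the symmetry breaking, though not in the background medium.

The closest earlier result is the theorem of Fefferman and Weinstein \cite{FW}. For a smooth honeycomb potential $V$ with a nonzero lowest Fourier coefficient, it gives Dirac points of $-\Delta+\lambda V$ for all $\lambda$ outside a countable closed set. The proof continues analytically from small $\lambda$, and it does not say whether a given $\lambda$ is exceptional. See also \cite{Grushin,BC}, and \cite{LWZ} for photonic operators. Dirac points have been constructed in several limits: strong binding \cite{FLW2}, subwavelength resonators \cite{AFHLY}, small obstacles \cite{LLZ}, and high contrast \cite{CW}, where a nondegeneracy condition is checked numerically. The no-fold condition was introduced in \cite{FLW1}. It was verified there for weak potentials, and in \cite{FLW2} for deep wells. Under spectral hypotheses of the above kind, interface modes and their properties are studied in \cite{FLW1,LWZ,Drouot,DW,LLQZ,AQ}. To our knowledge, the hypotheses had not been proved at a prescribed intermediate contrast.

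Several ideas in our proofs have precedents. Helffer, Hoffmann-Ostenhof and Nadirashvili \cite{HH,HHN} used the nodal sets of real parts of Bloch waves to study the first band on strips and rectangular lattices with reflection symmetry. Section \ref{sec-mirror} follows them in spirit, while Sections \ref{sec-lowest} and \ref{sec-dirac} use no reflection. Our sign theorem for a Jacobian is analogous to the univalence of periodic $\sigma$-harmonic maps \cite{AN}. The maximum principle behind that result is not available at the Dirac frequency, and we use a variational argument and Foster's identity \cite{Foster} instead. Lemma \ref{lem-path} is a form of the isoholonomic inequality (see \cite{Montgomery}). The approximate mode in Section \ref{sec-interface} is the domain wall ansatz of \cite{FLW1}.

The paper proceeds as follows. Section \ref{sec-lowest} determines the multiplicity and the zeros of the lowest Bloch modes at a corner of the Brillouin zone. Section \ref{sec-dirac} proves the existence of Dirac points. Section \ref{sec-mirror} treats structures with mirror symmetry, and Section \ref{sec-interface} constructs the interface modes.

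\section{Band structure and the lowest Bloch modes}\label{sec-lowest}

In this section we decompose the Bloch waves at a corner of the Brillouin zone by rotation symmetry, and we study the lowest mode of each class.

\subsection{Symmetry of the operator $\Lo$}

We identify $x=(x_1,x_2)$ with $x_1+ix_2$ and set
$$
\omega=e^{2\pi i/3},\quad h=\tfrac{\sqrt3}{2},\quad \Lambda=\Z+\Z e^{i\pi/3},\quad b=\tfrac12+\tfrac{ih}{3},\quad K=\big(\tfrac{4\pi}{3},0\big).
$$
Let $R_p(x)=p+\omega(x-p)$ be the rotation about $p$. An isometry $S$ with linear part $S_0$ is a symmetry of the structure if $\varepsilon\circ S=\varepsilon$, $V\circ S=V$ and $A\circ S=S_0AS_0^T$.

\begin{defn}
A structure is called trigonal if $R_0$ and the translations by $\Lambda$ are symmetries. It is a honeycomb structure if $x\mapsto-x$ is also a symmetry. A honeycomb structure is mirror-symmetric if $x\mapsto\bar x$ is a symmetry as well.
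\end{defn}

All structures in this paper are trigonal. Let $Y$ be a period cell, let $|\xi|_A^2=A\xi\cdot\bar\xi$, and define
$$
q_E(\psi)=\int_Y|\nabla\psi|_A^2+(V-E\varepsilon)|\psi|^2\,dx .
$$
The bands $E_1(k)\le E_2(k)\le\cdots$ are the eigenvalues of $\Lo$ with the form domain
$$
H^1_k=\{\psi\in H^1_{loc}:\ \psi(x+\lambda)=e^{ik\cdot\lambda}\psi(x)\ \text{for }\lambda\in\Lambda\}
$$
and the inner product $\int_Y\varepsilon\psi\bar\phi\,dx$. We use the following standard facts about weak solutions of $\Lo\psi=E\psi$ on a connected open subset of the plane. They are locally H\"older continuous, and a nonnegative solution is either positive or identically zero \cite[Chapter 8]{GT}. A solution that vanishes on an open set, or to infinite order at a point, vanishes identically \cite{Alessandrini}.

The centers of the threefold rotations form the set $P=P_0\cup P_1\cup P_{-1}$, where $P_l=lb+\Lambda$ and indices are taken modulo $3$. The points of $P_1\cup P_{-1}$ are the sites of the honeycomb. Let $\Lambda'=(1-\omega)\Lambda$, the lattice generated by $\frac32\pm ih$. We have $R_{lb+\lambda}(x)=R_0(x)+l+(1-\omega)\lambda$. Functions in $H^1_K$ are $\Lambda'$-periodic and satisfy $\psi(x+1)=\bar\omega\psi(x)$. Hence the eigenspaces of $R_0$ in $H^1_K$ are
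\begin{equation}\label{eq-Hj}
H_j=\{\psi\in H^1_{loc}:\ \psi\circ R_p=\omega^{j-l}\psi\ \text{for all }l\text{ and }p\in P_l\},\qquad j=0,1,-1 .
\end{equation}
They reduce $\Lo$. We denote by $\nu_j$ the lowest eigenvalue of $\Lo$ in $H_j$, and by $\Phi_j$ an eigenfunction with $\int_Y\varepsilon|\Phi_j|^2=1$. By \eqref{eq-Hj}, $\Phi_j$ vanishes on $P\setminus P_j$. For a honeycomb structure, the map $\psi(x)\mapsto\overline{\psi(-x)}$ exchanges $H_1$ and $H_{-1}$, so that $\nu_1=\nu_{-1}$. We also need the space
$$
H_\Gamma=\{\psi\in H^1_{loc}:\ \psi\circ R_p=\omega\psi\ \text{for all }p\in P\},
$$
whose elements are $\Lambda$-periodic.

\subsection{An inequality for pairs of Bloch waves}

Let $\theta=2\pi/3$. For a map $z=(z_1,z_2)$ into the unit sphere of $\C^2$, set
$$
\beta=\Im(\bar z_1dz_1+\bar z_2dz_2),\qquad \gamma=z_1dz_2-z_2dz_1 .
$$
Then $|dz|^2=\beta^2+|\gamma|^2$.

\begin{lem}\label{lem-path}
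For every piecewise $C^1$ path on the unit sphere from a point $z$ to $\omega z$ or to $\bar\omega z$, there holds
$$
\int\big(\beta^2+\tfrac23|\gamma|^2\big)^{1/2}\ge\theta .
$$
\end{lem}

\pf By conjugation we may assume that the end point is $\omega z$. Let $B=\int\beta$ and $\ell=\int|\gamma|$. By Minkowski's inequality, it suffices to show that $B^2+\frac23\ell^2\ge\theta^2$. If $\ell=0$, the path stays on the circle $\{e^{it}z\}$, so $B\in\theta+2\pi\Z$ and the claim holds.

Let $\ell>0$. Multiplying the path by $e^{i\tau}$ adds $d\tau$ to $\beta$ and leaves $|\gamma|$ unchanged. Choose $\tau$, with initial value $0$, such that $\beta+d\tau=\ell^{-1}(B+\pi-\theta)|\gamma|$. The new path joins $z$ to $-z$, so its length is at least $\pi$. This means that $(B+\pi-\theta)^2+\ell^2\ge\pi^2$. Therefore
$$
B^2+\tfrac23\ell^2\ge B^2+\tfrac23\big(\pi^2-(B+\pi-\theta)^2\big)=\theta^2+\tfrac13(B-\theta)^2 .
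$$
\qed

\begin{prop}\label{prop-pair}
Fix $j$. If $\psi_1,\psi_2$ both belong to $H_j$, or both belong to $H_\Gamma$, then
\begin{equation}\label{eq-pair}
q_{\nu_j}(\psi_1)+q_{\nu_j}(\psi_2)\ge\frac13\int_Y\frac{|\psi_1\nabla\psi_2-\psi_2\nabla\psi_1|_A^2}{|\psi_1|^2+|\psi_2|^2}\,dx,
\end{equation}
where the integrand is set to zero at common zeros.
\end{prop}

\pf Write $\Psi=(\psi_1,\psi_2)$. By density and Fatou's lemma, we may assume that $\Psi$ is smooth. We may also assume that it has no zeros outside $P$. Indeed, let $\chi$ be a smooth function in the same space that vanishes only in $P$. The image of $\Psi/\chi$ has measure zero in $\C^2$, so $\Psi$ can be replaced by $\Psi-w\chi$ for arbitrarily small $w\in\C^2$.

Let $r=|\Psi|$ and $z=\Psi/r$. The seminorm $\rho=(\beta^2+\frac23|\gamma|^2)^{1/2}$ on tangent vectors is invariant under all $R_p$, $p\in P$. The quotient of $\R^2\setminus P$ by the group of these rotations is a sphere $S$ with three punctures $p_0,p_1,p_{-1}$. For a closed curve in $S$, consider its winding number in the annulus obtained by filling in $p_j$, counted positively around $p_{j-1}$.

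A simple closed curve has winding number $0$ or $\pm1$. In the latter case, one of its sides contains only the puncture $p_{j-1}$ or only the puncture $p_{j+1}$. Along a lift of the curve to the plane, $z$ is then multiplied by $\omega$ or $\bar\omega$. By Lemma \ref{lem-path}, the $\rho$-length of the curve is at least $\theta$. An arbitrary closed curve can be approximated by curves with finitely many self-intersections, and these can be cut into simple loops. Hence a closed curve with winding number $n$ has length at least $|n|\theta$.

Let $\hat S$ be the infinite cyclic cover of $S$ defined by the winding number, with deck transformation $\mathsf T$ and $\rho$-distance $d$. Fix $x_0\in\hat S$ and set
$$
\varphi(x)=\inf_{n\in\Z}\big\{d(\mathsf T^nx_0,x)+n\theta\big\}.
$$
Since $d(\mathsf T^nx_0,x_0)\ge|n|\theta$, the infimum is finite. The function $\varphi$ is locally Lipschitz, $\varphi\circ\mathsf T=\varphi+\theta$, and at almost every point $|d\varphi(\xi)|\le\rho(\xi)$ for all $\xi$. Thus $e^{i\varphi}$ defines a function on $\R^2\setminus P$ with the transformation rule \eqref{eq-Hj}. Writing $A=\xi_1\xi_1^T+\xi_2\xi_2^T$ at each point, we obtain
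$$
|\nabla(re^{i\varphi})|_A^2\le|\nabla r|_A^2+r^2|\beta|_A^2+\tfrac23r^2|\gamma|_A^2
=|\nabla\psi_1|_A^2+|\nabla\psi_2|_A^2-\tfrac13r^2|\gamma|_A^2 .
$$
Isolated points are removable for bounded functions of finite energy, so $re^{i\varphi}\in H_j$. The inequality $q_{\nu_j}(re^{i\varphi})\ge0$ gives \eqref{eq-pair}. \qed

\subsection{Multiplicity and zeros of the lowest modes}

\begin{thm}\label{thm-simple}
For every trigonal structure and every $j$, the eigenvalue $\nu_j$ is simple in $H_j$, and the zero set of $\Phi_j$ is exactly $P\setminus P_j$. Moreover, $q_{\nu_j}\ge0$ on $H_\Gamma$.
\end{thm}

\pf The last assertion is \eqref{eq-pair} with $\psi_2=0$. Suppose that an eigenfunction $\Phi\in H_j$ for $\nu_j$ vanishes at a point $p\notin P\setminus P_j$. There is $\chi\in H_j$ that equals $1$ on a disc $B$ centered at $p$. Apply \eqref{eq-pair} to $(\Phi,t\chi)$ with $0<t<1$, and divide by $t^2$. This gives
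$$
\int_B\frac{|\nabla\Phi|^2}{|\Phi|^2+t^2}\,dx\le C
$$
with $C$ independent of $t$. So the functions $F_t=\log(|\Phi|^2+t^2)$ have bounded Dirichlet integrals on $B$. They are uniformly bounded on some open subset of $B$, because $\Phi\not\equiv0$ on $B$. Hence they are bounded in $H^1(B)$. By the Cauchy--Schwarz inequality, the mean of $F_t$ over the circle $|x-p|=t$ is $O(|\log t|^{1/2})$ as $t\to0$. On the other hand, the H\"older continuity of $\Phi$ shows that this mean is at most $-c|\log t|$ for some $c>0$ and all small $t$. This is a contradiction.

If there were two independent eigenfunctions, a nontrivial combination of them would vanish at any prescribed point. Hence $\nu_j$ is simple. \qed

\section{Dirac points for general honeycomb structures}\label{sec-dirac}

Throughout this section we assume that
\begin{equation}\label{eq-deg}
\nu_1=\nu_{-1}=:E^* .
\end{equation}
This holds for every honeycomb structure. Any other coincidence between two of the $\nu_j$ can be brought to this form by moving the origin to another center.

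\begin{defn}
The pair $(K,E^*)$ is called a Dirac point if $E^*$ has multiplicity two in $H^1_K$ and there are $n\ge1$ and $v>0$ such that, as $p\to0$,
$$
E_n(K+p)=E^*-v|p|+O(|p|^2),\qquad E_{n+1}(K+p)=E^*+v|p|+O(|p|^2).
$$
\end{defn}

\subsection{The Dirac velocity}

The forms $\psi\mapsto q_0(e^{ip\cdot x}\psi)$ on $H^1_K$ depend polynomially on $p$. By perturbation theory \cite[Chapter VII]{Kato}, the bands through $(K,E^*)$ are given, up to $O(|p|^2)$, by $E^*$ plus the eigenvalues of the Hermitian form
\begin{equation}\label{eq-kp}
(\psi,\phi)\mapsto-ip\cdot\int_YA(\bar\phi\nabla\psi-\psi\nabla\bar\phi)\,dx
\end{equation}
on the eigenspace. For $\psi=\phi=\Phi_{\pm1}$, the integral is a rotation-invariant vector, so it vanishes. Set
$$
\mathcal J=A\big(\overline{\Phi_{-1}}\,\nabla\Phi_1-\Phi_1\nabla\overline{\Phi_{-1}}\big),\qquad f=\overline{\Phi_{-1}}\big/\Phi_1 .
$$
The rotation by $2\pi/3$ multiplies the vector $\int_Y\mathcal J$ by a non-real number. Hence $\int_Y\mathcal J=c\,(1,\pm i)$ for some $c\in\C$. We define the Dirac velocity by $v=|c|$. After a change of the phase of $\Phi_{-1}$, the restriction of \eqref{eq-kp} to the span of $\Phi_1,\Phi_{-1}$ has the matrix
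\begin{equation}\label{eq-M}
M(p)=v\,(p_1\sigma_1\pm p_2\sigma_2),
\end{equation}
where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. We regard $f$ as a map into $\R^2$ and write $\det\nabla f$ for its Jacobian.

\begin{lem}\label{lem-velocity}
There holds
$$
v^2=|Y|\,\Big|\int_Y|\Phi_1|^4\det A\,\det\nabla f\,dx\Big| .
$$
Moreover, $\det\nabla f$ is nonzero on a set of positive measure.
\end{lem}

\pf The field $\mathcal J$ is periodic and locally square integrable. It is divergence-free, since $\Phi_1$ and $\overline{\Phi_{-1}}$ solve the same equation. Thus it is the sum of its mean and the rotated gradient of a periodic $H^1$ function. It follows that
$$
|Y|\int_Y\det(\Re\mathcal J,\Im\mathcal J)\,dx=\det\Big(\Re\int_Y\mathcal J,\ \Im\int_Y\mathcal J\Big)=\pm v^2 .
$$
Since $\mathcal J=-\Phi_1^2A\nabla f$, the integrand equals $|\Phi_1|^4\det A\det\nabla f$.

By Theorem \ref{thm-simple}, $f$ is continuous and of class $H^1$ on a small disc $B$ centered at $b$, and it vanishes there only at $b$. As $f\circ R_b=\bar\omega f$, its winding number along $\partial B$ is congruent to $-1$ modulo $3$. This number equals $\int_B\phi(f)\det\nabla f\,dx$ for any test function $\phi$ of integral one supported sufficiently near $0$. Hence the Jacobian does not vanish almost everywhere. \qed

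It remains to show that the Jacobian does not change sign. Its sign at a point is the orientation of a zero of $\overline{\Phi_{-1}}-w\Phi_1$, where $w$ is the value of $f$ at that point. We will regard these zeros as charges in an electrical network.

\subsection{Integer charges in a network}

Let $\kappa_{il}=\kappa_{li}>0$ for all distinct $i,l\in\{1,\dots,N\}$. For $y\in\R^N$, and for $c\in\R^N$ with $\sum c_i=0$, define
\begin{equation}\label{eq-network}
\Di(y)=\sum_{i<l}\kappa_{il}(y_i-y_l)^2,\qquad \En(c)=\max_y\big\{2c\cdot y-\Di(y)\big\}.
\end{equation}
We denote the standard basis vectors by $e_i$.

\begin{lem}\label{lem-network}
Let $a_i\ge0$ and $\sum a_i=1$. If $n$ minimizes $\En(a-n)$ among all $n\in\Z^N$ with $\sum n_i=1$, then $n=e_i$ for some $i$.
\end{lem}

\pf Suppose that $n_i=0$, and consider only competitors whose $i$-th entry is zero. Maximization over $y_i$ in \eqref{eq-network} removes the node $i$. With $\kappa_i=\sum_{l\ne i}\kappa_{il}$, it adds the constant $a_i^2/\kappa_i$ to the energy and replaces $\kappa_{lm}$ and $a_l$ by
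$$
\kappa_{lm}+\kappa_{il}\kappa_{im}/\kappa_i\qquad\text{and}\qquad a_l+a_i\kappa_{il}/\kappa_i .
$$
The hypotheses are preserved. We may therefore assume that no $n_i$ is zero, and we must show that $N=1$.

Let $N\ge2$, $c=a-n$, and let $y$ be a maximizer in \eqref{eq-network}, so that $c_i=\sum_l\kappa_{il}(y_i-y_l)$. Put $\mathcal R_{il}=\En(e_i-e_l)>0$. We have
$$
\En\big(c\pm(e_i-e_l)\big)=\En(c)\pm2(y_i-y_l)+\mathcal R_{il},
$$
so minimality gives $|y_i-y_l|\le\mathcal R_{il}/2$. Foster's identity states that $\sum_{i<l}\kappa_{il}\mathcal R_{il}=N-1$. Indeed, the sum is the trace of the product of the matrices of $\Di$ and $\En$, which are inverse to each other on the vectors with sum zero.

Let $I=\{i:n_i<0\}$. Then
$$
\frac{N-1}2\le\frac{\sum_i|n_i|-1}2=\sum_{i\in I}|n_i|\le\sum_{i\in I}c_i
=\sum_{i\in I,\,l\notin I}\kappa_{il}(y_i-y_l)\le\frac12\sum_{i\in I,\,l\notin I}\kappa_{il}\mathcal R_{il}\le\frac{N-1}2 .
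$$
Equality in the first step forces $|n_i|=1$ for all $i$, so $N$ is odd and $N\ge3$. Equality in the last step requires that every pair of nodes have exactly one member in $I$. This is impossible for $N\ge3$. \qed

\subsection{Orientation of the zeros}

\begin{prop}\label{prop-sign}
Under assumption \eqref{eq-deg}, there holds $\det\nabla f\le0$ almost everywhere.
\end{prop}

\pf \emph{Step 1. A common variational problem.} Let $G$ be the group generated by the rotations $R_\lambda$, $\lambda\in\Lambda$, and let
$$
\mathcal X=\{g\in H^1_{loc}:\ g\circ R_\lambda=\omega g\ \text{for all }\lambda\in\Lambda\}.
$$
The translations in $G$ form the lattice $\Lambda'$. The quotient $\Sigma=\R^2/G$ is a sphere with three cone points, which are the images of $\Lambda$. Integrals over $\Sigma$ are computed on a fundamental domain in the plane, and $q$ denotes the form $q_{E^*}$ integrated over $\Sigma$.

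Decomposing with respect to the characters of $\Lambda/\Lambda'$, we find the $q$-orthogonal sum
$$
\mathcal X=H_1\oplus\overline{H_{-1}}\oplus H_\Gamma ,
$$
where the bar denotes complex conjugation. By Theorem \ref{thm-simple}, $q\ge0$ on $\mathcal X$. For every $w\in\C$, the function $g=\overline{\Phi_{-1}}-w\Phi_1$ satisfies $q(g)=0$, so it is a minimizer.

\medskip
\emph{Step 2. The charges.} In Steps 2 and 3 we assume that the coefficients are smooth. Suppose that $\det\nabla f>0$ at some point outside $P$. By Sard's theorem, there is a regular value $w\ne0$ of $f$ that is attained at such a point. The zeros of $g=\overline{\Phi_{-1}}-w\Phi_1$ outside $\Lambda$ are then nondegenerate, and one of them has index $+1$.

At $\lambda\in\Lambda$ the matrix $A$ is scalar by symmetry. So the leading Taylor term of $g$ is a homogeneous harmonic polynomial. The rule $g\circ R_\lambda=\omega g$ forces it to be a multiple of a single monomial $(x-\lambda)^m$ or $\overline{(x-\lambda)}^{\,m}$, with $m\ge1$. Thus $g$ has finitely many zeros $z_1,\dots,z_N$ on $\Sigma$, including the cone points. Near each zero, $r=|g|$ is comparable to a positive power of the distance to it.

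On $\Omega=\Sigma\setminus\{z_1,\dots,z_N\}$, consider the closed form $\eta_0=\Im(dg/g)$. Its period around $z_i$ is $2\pi(a_i-n_i)$, where $n_i\in\Z$, and $a_i$ equals $1/3$ at the cone points and $0$ elsewhere. The periods sum to zero, so $\sum n_i=1$. At the zero of index $+1$ we have $n_i=-1$.

For $c\in\R^N$ with sum zero, let $\En_0(c)$ be the infimum of
$$
\|\eta\|^2=\int_\Sigma r^2|\eta|_A^2\,dx
$$
over the smooth closed real forms $\eta$ on $\Omega$ with periods $2\pi c_i$. It is finite, because there are such forms that grow only like the inverse distance to the zeros. If $c=a-n'$ with $n'\in\Z^N$ and $\|\eta\|<\infty$, then $r\exp(i\int\eta)$ belongs to $\mathcal X$ and has energy $q(r)+\|\eta\|^2$. For $\eta=\eta_0$ this function is $g$, up to a constant phase. Hence $n$ minimizes $\En_0(a-n')$ among the integer vectors $n'$ with sum one.

\medskip
\emph{Step 3. The network.} We show that $\En_0=4\pi^2\En$ for a network of the form \eqref{eq-network}. Let $\mathcal U$ be the space of real functions $u\in H^1_{loc}(\Omega)$ with
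$$
\|du\|_*^2=\int_\Sigma\frac{|\nabla u|_A^2}{r^2\det A}\,dx<\infty .
$$
The norm $\|\cdot\|_*$ on forms is dual to $\|\cdot\|$ under the wedge product.

Let $\varrho$ be the distance to $z_i$, and let $r$ be comparable to $\varrho^m$ near $z_i$. We apply Hardy's inequality to the circular means of $u$, and Poincar\'e's inequality on the circles. They give a unique number $u_i$ such that, on a small disc about $z_i$,
$$
\int\varrho^{-2m-2}|u-u_i|^2\,dx\le C\int\varrho^{-2m}|\nabla u|^2\,dx .
$$
Cutting off $u-u_i$, we see that the functions which are constant near each $z_i$ are dense in $\mathcal U$. By Stokes' theorem and density,
\begin{equation}\label{eq-stokes}
\int_\Sigma\eta\wedge du=2\pi\sum_ic_iu_i
\end{equation}
for all $u\in\mathcal U$ and all closed $\eta$ with finite norm and periods $2\pi c_i$. In particular, the differences $u_i-u_l$ are bounded functionals on the Hilbert space $\mathcal U/\R$.

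Consider a form with finite norm $\|\cdot\|_*$ that annihilates all smooth exact forms of finite norm $\|\cdot\|$. Testing with functions of compact support in $\Omega$ shows that it is closed. Testing with functions that are constant near the $z_i$ shows that its periods vanish. So it equals $du$ for some $u\in\mathcal U$. Conversely, every such $du$ annihilates the exact forms by \eqref{eq-stokes}. Hilbert space duality now gives
$$
\En_0(c)=4\pi^2\max_y\big\{2c\cdot y-\Di(y)\big\},\qquad \Di(y):=\min\big\{\|du\|_*^2:\ u_i=y_i\text{ for all }i\big\}.
$$
The nonnegative quadratic form $\Di$ vanishes on constant vectors. So it has the form \eqref{eq-network} with real coefficients
$$
4\kappa_{il}=\Di(e_i-e_l)-\Di(e_i+e_l).
$$
The minimizers defining $\Di$ solve a locally uniformly elliptic equation on the connected set $\Omega$. The minimizer $u$ for $e_i-e_l$ takes both signs. The function $|u|$ has the same energy and the values $e_i+e_l$. It is not a minimizer, since it is nonnegative, nontrivial and vanishes somewhere in $\Omega$. Therefore $\kappa_{il}>0$.

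Lemma \ref{lem-network} now shows that no $n_i$ is negative, in contradiction with Step 2. This proves the proposition for smooth coefficients.

\medskip
\emph{Step 4. Measurable coefficients.} By Theorem \ref{thm-simple}, $|\Phi_1|>|\Phi_{-1}|$ near $P_1$. Choose a smooth trigonal function $W\ge0$, not identically zero, supported in that region. If $V$ is replaced by $V+sW$, then $\nu_1-\nu_{-1}$ has positive derivative at $s=0$, so it changes sign there.

Mollify $\varepsilon$, $A$ and $V$ with radial kernels. The new coefficients are trigonal, obey the same bounds, and converge almost everywhere. The corresponding forms are uniformly coercive, up to an $L^2$ term, and converge strongly on $H^1$. Hence the eigenvalues $\nu_j$ converge for each $s$. By the intermediate value theorem, we can restore \eqref{eq-deg} for the mollified structures by adding terms $sW$ with $s\to0$. Since the $\nu_j$ are simple, the eigenfunctions converge in $H^1_{loc}$ after a choice of phases. Along a subsequence, they and their gradients converge almost everywhere. The inequality $\det\nabla f\le0$ passes to the limit. \qed

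\subsection{Existence of Dirac points}

\begin{thm}\label{thm-dirac}
Let $\Lo$ be any honeycomb structure, or more generally any trigonal structure satisfying \eqref{eq-deg}. Then $E^*$ is a simple eigenvalue in each of $H_1$ and $H_{-1}$, and
\begin{equation}\label{eq-v}
v^2=|Y|\int_Y|\Phi_1|^4\det A\,|\det\nabla f|\,dx>0 .
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[(1)] If $E^*$ is not an eigenvalue in $H_0$, then $(K,E^*)$ is a Dirac point with velocity $v$. It joins the first two bands if and only if $E^*<\nu_0$.
\item[(2)] If $E^*$ is an eigenvalue in $H_0$, then the highest band through $(K,E^*)$ is at least $E^*+v|p|+O(|p|^2)$ at $K+p$, and the lowest is at most $E^*-v|p|+O(|p|^2)$.
\end{enumerate}
\end{thm}

\pf Simplicity was proved in Theorem \ref{thm-simple}. Formula \eqref{eq-v} follows from Lemma \ref{lem-velocity} and Proposition \ref{prop-sign}. In case (1), the eigenspace is spanned by $\Phi_{\pm1}$, and the matrix \eqref{eq-M} has eigenvalues $\pm v|p|$. In case (2), this matrix is a restriction of the form \eqref{eq-kp}, and the min-max principle applies. \qed

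\begin{cor}\label{cor-uniform}
For every $C\ge1$ there is $v_0>0$ such that $v\ge v_0$ for all honeycomb structures with $C^{-1}\le\varepsilon\le C$, $C^{-1}Id\le A\le C\,Id$ and $|V|\le C$.
\end{cor}

\pf Take a sequence of such structures. By the compactness theorem for H-convergence \cite{MT}, we may assume that $A^{(n)}$ H-converges and that $\varepsilon^{(n)},V^{(n)}$ converge weakly-$*$. The limit is a honeycomb structure with the same bounds. The eigenvalues in each $H_j$ converge. After a choice of phases, $\Phi_j^{(n)}\to\Phi_j$ strongly and $A^{(n)}\nabla\Phi_j^{(n)}\rightharpoonup A\nabla\Phi_j$ weakly in $L^2_{loc}$. So $\int_Y\mathcal J^{(n)}$ converges, and the velocities tend to the velocity of the limit. This is positive by Theorem \ref{thm-dirac}. \qed

\begin{rem}
If $E_1(K)$ is simple, the class $j$ with $\nu_j=E_1(K)$ is an analogue of the parity index of \cite{LZ}. By Theorem \ref{thm-dirac}, it can change along a continuous family of trigonal structures only at a linear band crossing.
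\end{rem}

\section{Honeycomb structures with mirror symmetry}\label{sec-mirror}

In this section $\Lo$ is a mirror-symmetric honeycomb structure. The reflections in the lines $x_2\in h\Z$ and $x_1\in\frac12\Z$, and in their rotations, are then symmetries. We use three open triangles:
$$
T\ \text{with vertices }0,\,1,\,e^{i\pi/3},\qquad \tau\ \text{with vertices }0,\,b,\,\bar b,\qquad \tau_0\ \text{with vertices }0,\,\tfrac12,\,b .
$$
The triangle $T$ is centered at $b$, and $\tau_0$ is a fundamental domain for the group generated by the reflections. We also set
$$
Q=(0,\tfrac32)\times(0,h),\qquad \iota(x)=\tfrac32+ih-x .
$$
The half-turn $\iota$ is a symmetry of the structure and maps $Q$ to itself.

\subsection{Phases of the Bloch modes}

\begin{lem}\label{lem-phase}
The modes can be normalized such that $\Phi_{-1}(x)=\Phi_1(\bar x)$, $\Phi_0(x)=\Phi_0(\bar x)$, and the following hold for each $j$. The argument of $\Phi_j$ equals $\pi/6$ on the two sides of $\tau$ that meet at its vertex in $P_j$, it equals $-\pi/6$ on the third side, and $|\arg\Phi_j|<\pi/6$ in $\tau$.
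\end{lem}

\pf If $S$ is the reflection in a side of $\tau$, then $\psi\mapsto\overline{\psi\circ S}$ preserves $H_j$. By simplicity, there is a real number $\alpha_S$ with
\begin{equation}\label{eq-schwarz}
\Phi_j\circ S=e^{2i\alpha_S}\overline{\Phi_j}.
\end{equation}
By Theorem \ref{thm-simple}, we can write $\Phi_j=re^{i\varphi}$ with $\varphi$ continuous on $\bar\tau$ except at the two vertices outside $P_j$. By \eqref{eq-schwarz}, $\varphi$ equals a constant $\varphi_+$ on the two sides that meet in $P_j$, and a constant $\varphi_-$ on the third side. The product of the reflections in two sides is a rotation about their common vertex. Comparing \eqref{eq-schwarz} with \eqref{eq-Hj}, we get $\varphi_+-\varphi_-\in\frac\pi3+\pi\Z$.

Every $H^1$ function on $\tau$ with boundary values in the same real lines as $\Phi_j$ extends by \eqref{eq-schwarz} to an element of $H_j$. If $\varphi_+-\varphi_-\ne\pi/3$, an affine contraction of the phase would give such a function with smaller energy. Hence we may normalize $\varphi_\pm=\pm\pi/6$. Truncating the phase shows in the same way that $|\varphi|\le\pi/6$. The inequality is strict in $\tau$ by the strong maximum principle for $\nabla\cdot(r^2A\nabla\varphi)=0$.

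The reflection $x\mapsto\bar x$ maps $H_j$ to $H_{-j}$ and respects this normalization. This gives the two identities. \qed

We keep this normalization in the rest of the section, and we set $D=\Phi_1-\Phi_{-1}$. This function is odd in $x_2$ and vanishes on the lines $x_2\in h\Z$.

\begin{lem}\label{lem-rectangle}
The first Dirichlet eigenvalue of $\Lo$ on $Q$ equals $E^*$. Moreover,
\begin{equation}\label{eq-D}
D\ne0\ \text{ and }\ \frac\pi6<\arg D<\frac\pi2\quad\text{in }\tau_0,\qquad\qquad |\Phi_1|>|\Phi_{-1}|\quad\text{a.e.\ in }T .
\end{equation}
\end{lem}

\pf Let $\vartheta_l=\frac\pi2-\frac{l\pi}3$. From \eqref{eq-schwarz} for the line $x_1=\frac12$ and from $D(x+1)=\bar\omega D(x)$, we see that $D$ takes values in $e^{i\vartheta_l}\R$ on the line $x_1=l/2$. Hence $u_l=\Im(e^{-i\vartheta_l}D)$ vanishes on the boundary of $Q+l/2$. It is nontrivial, because $D$ and $\bar D$ have different quasi-momenta. Thus the first Dirichlet eigenvalue $E$ of $Q$ satisfies $E\le E^*$.

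Let $u$ be the positive eigenfunction for $E$, extended to a solution on the plane by odd reflections. Then $u(-x)=u(x)$ and $u\circ\iota=u$. Together with the oddness in $x_2$, this shows that $u$ is $\Lambda'$-periodic. Decompose it into components with quasi-momenta $0,K,-K$. The periodic component is odd in $x_1$ and $x_2$, so it vanishes on the boundary of $(0,\frac12)\times(0,h)$. It is zero, since this smaller rectangle has first eigenvalue greater than $E$. As $u$ is real, its component in $H^1_K$ is therefore nonzero. The $H_0$-part of that component is odd in $x_2$ and rotation-invariant, so it vanishes on $\partial T$. Since $T\subset Q$, it is zero for the same reason. Hence $E$ is an eigenvalue in $H_1$ or $H_{-1}$, and $E=E^*$.

The rectangles $Q+l/2$ are related by symmetries. So each $u_l$ is a first eigenfunction and has no zero in $Q+l/2$. It follows that on each open rectangle of the grid $\{x_1\in\frac12\Z\}\cup\{x_2\in h\Z\}$, the function $D$ avoids the three lines $e^{i\vartheta_l}\R$. It therefore takes values in one of the six open sectors between them. On $(0,\frac12)\times(0,h)$, the closure of this sector contains $D(b)=\Phi_1(b)$, which has argument $\pi/6$. It also contains the values of $D$ on $\{0\}\times(0,h)$, which are imaginary and nonzero. This proves the first part of \eqref{eq-D}.

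Finally, let $D_l=D\circ R_0^l=\omega^l\Phi_1-\omega^{-l}\Phi_{-1}$ for $l=0,1,2$. Then
$$
D_0+D_1+D_2=0,\qquad \Im(\overline{D_0}D_1)=h\big(|\Phi_1|^2-|\Phi_{-1}|^2\big).
$$
Each triangle $R_0^l\tau_0$ lies in one rectangle of the grid, so each $D_l$ maps $\tau_0$ into one sector. If $|\Phi_1|=|\Phi_{-1}|$ at a point of $\tau_0$, the three values $D_l$ at that point lie on one real line. Then the three sectors are equal or opposite. Apart from the origin, their closures meet only two of the lines $e^{i\vartheta_l}\R$. But the nonzero values $D_l(b)=\omega^l\Phi_1(b)$ lie on all three. Hence $|\Phi_1|-|\Phi_{-1}|$ has no zero in $\tau_0$. It is positive near $b$, and the symmetries of $T$ give the second part of \eqref{eq-D}. \qed

\subsection{The no-fold condition}

The zigzag interface is parallel to the lattice vector $(1,0)$. The quasi-momenta that have the same component as $K$ along it are $K+(0,p)$, where $p$ is defined modulo $2\pi/h$.

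\begin{lem}\label{lem-mixed}
Assume that $E^*<\nu_0$. Consider $\Lo$ on $Q$ with Dirichlet conditions on the vertical sides and Neumann conditions on the horizontal sides. Counting multiplicity, it has at most one eigenvalue $E\le E^*$ with an $\iota$-even eigenfunction.
\end{lem}

\pf Let $q$ be the form $q_{E^*}$ integrated over $Q$. We first show that $q(u)\ge0$ for every $\iota$-odd $u$ in the form domain. Extend $u$ by odd reflection in the vertical sides and even reflection in the horizontal ones. Then $u(-x)=-u(x)$, so the extension is $\Lambda'$-periodic. Its components with quasi-momenta $\pm K$ have nonnegative energy, since $E_1(\pm K)=E^*$. Its periodic component is odd in $x_1$ and vanishes on the lines $x_1\in\frac12\Z$. Multiplying it by $\omega^l$ on the strip $l/2<x_1<(l+1)/2$ gives an element of $H^1_K$ with the same energy. Hence $q(u)\ge0$.

If the lemma were false, there would be a real $\iota$-even eigenfunction $u$ that changes sign and has eigenvalue $E\le E^*$. Let $O$ be a component of $\{u\ne0\}$ in the closed rectangle. Then $u1_O$ is in the form domain and $q(u1_O)\le0$.

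We claim that $\iota O=O$. Otherwise $u1_O-u1_{\iota O}$ is a nonzero odd function with $q\le0$. By the first paragraph it is a minimizer, and hence a solution in $Q$. But it vanishes on the open set where $u$ has the opposite sign, which contradicts unique continuation.

Next, $O$ contains a point of a horizontal side. Otherwise $u1_O\in H^1_0(Q)$, and by Lemma \ref{lem-rectangle} it would be a first Dirichlet eigenfunction. This is impossible, since it vanishes on an open set.

Thus $\{u>0\}$ contains a path that joins two opposite boundary points $x$ and $\iota x$, and so does $\{u<0\}$. The two pairs of end points alternate along $\partial Q$. So the paths intersect, which is a contradiction. \qed

\begin{thm}\label{thm-nofold}
Let $\Lo$ be a mirror-symmetric honeycomb structure with $E^*<\nu_0$. Then the no-fold condition holds for the zigzag interface:
$$
E_1\big(K+(0,p)\big)<E^*<E_2\big(K+(0,p)\big)\qquad\text{for all }p\notin\tfrac{2\pi}h\Z .
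$$
\end{thm}

\pf Let $k=K+(0,p)$. We regard $H^1_k$ as a space of functions on the strip $0<x_2<h$ with $\psi(x+1)=\bar\omega\psi(x)$, whose traces on the two sides are related by a phase. It contains the restriction of $D$, since both traces of $D$ vanish. Hence $E_1(k)\le E^*$. If equality holds, the extension of this restriction with quasi-momentum $k$ is a solution. It equals $D$ by unique continuation, and so $p\in\frac{2\pi}h\Z$.

Next let $\mathcal N$ be the operator on the same strip with Neumann conditions. By even reflection, its eigenfunctions become solutions on the plane with period $2h$ in $x_2$. We can choose them to have quasi-momentum $K$ or $\tilde K=K+(0,\pi/h)$. Since $E^*<\nu_0$, the only eigenfunction of the first kind with eigenvalue at most $E^*$ is $\Phi_1+\Phi_{-1}$, up to a factor.

The eigenfunctions $\psi$ of the second kind can be chosen such that $\psi(-\bar x)=\overline{\psi(x)}$. Then $u=\Im\psi$ is odd in $x_1$, even in $x_2$, and satisfies $u(x+\frac32+ih)=-u(x)$. It is therefore an $\iota$-even eigenfunction of the problem in Lemma \ref{lem-mixed}. The map $\psi\mapsto u$ is injective, as $\psi$ and $\bar\psi$ have different quasi-momenta. So there is at most one eigenfunction of the second kind with eigenvalue at most $E^*$.

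Now suppose that $E_2(k)\le E^*$. The span of the first two Bloch modes at $k$ contains a function $\psi\ne0$ that is orthogonal to that eigenfunction, if it exists. Since $q_{E^*}(\psi)\le0$, the spectral theorem for $\mathcal N$ shows that $\psi$ is a multiple of $\Phi_1+\Phi_{-1}$ on the strip. In particular $q_{E^*}(\psi)=0$, so $\psi$ is a Bloch mode at $k$ with eigenvalue $E^*$. Unique continuation again gives $p\in\frac{2\pi}h\Z$. \qed

\subsection{Order of the bands for monotone structures}

\begin{defn}\label{def-monotone}
A mirror-symmetric honeycomb structure is called monotone if $A=Id$, $V\ge0$, the functions $\varepsilon$ and $-V$ are nondecreasing in $x_1$ and in $x_2$ on $\tau_0$, and they are not both constant almost everywhere.
\end{defn}

For Schr\"odinger operators the condition $V\ge0$ is only a normalization. On $\tau_0$, the distance to the honeycomb sites is $|x-b|$, which decreases in both variables. The distance to $\Lambda$ is $|x|$, which increases in both. Hence the following structures are monotone, whenever they are not homogeneous:
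\begin{enumerate}
\item[(i)] circular rods of any radius centered at the honeycomb sites, in a background of lower permittivity;
\item[(ii)] circular holes of any radius centered at $\Lambda$, in a background of higher permittivity;
\item[(iii)] any bounded potential that is a nondecreasing function of the distance to the honeycomb sites;
\item[(iv)] the optical lattice potential $\lambda F$ for any $\lambda>0$, where
$$
F(x)=3+2\cos(2\pi x_2/h)+4\cos(2\pi x_1)\cos(\pi x_2/h).
$$
\end{enumerate}
For (iv), note that on $\tau_0$
\begin{equation}\label{eq-F}
-\partial_1F=8\pi\sin(2\pi x_1)\cos\frac{\pi x_2}h>0,\qquad
-\partial_2F=\frac{4\pi}h\sin\frac{\pi x_2}h\Big(2\cos\frac{\pi x_2}h+\cos2\pi x_1\Big)>0 .
\end{equation}

\begin{thm}\label{thm-order}
For every monotone structure there holds $E^*<\nu_0$. Consequently, the first two bands meet at a Dirac point, and the no-fold condition holds for the zigzag interface.
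\end{thm}

\pf Let $E>0$ and $W=V-E\varepsilon$. Let $X$ be a real $C^1$ vector field that is covariant under all the reflections and has positive components in $\tau_0$. We claim that
\begin{equation}\label{eq-positive}
\int_YW\,\nabla\cdot X\,dx>0 .
\end{equation}
Indeed, the integral is $12$ times the integral over $\tau_0$, and $X$ is tangent to $\partial\tau_0$. So it equals $-12\int_{\tau_0}X\cdot\nabla W$. The components of $\nabla W$ are nonpositive measures on $\tau_0$, and they are not both zero.

We first show that $\nu_0\ne E^*$. Suppose that $\nu_0=E^*$ and take $E=E^*$, which is positive. The modes $\Phi_j$ are of class $C^1\cap H^2_{loc}$ and satisfy $\Delta\Phi_j=W\Phi_j$. Hence, for $l=1,2$,
\begin{equation}\label{eq-force}
\int_YW\,\partial_l(\overline{\Phi_0}\Phi_j)\,dx=\int_Y\big(\Delta\overline{\Phi_0}\,\partial_l\Phi_j+\Delta\Phi_j\,\partial_l\overline{\Phi_0}\big)\,dx=-\int_Y\partial_l\big(\nabla\overline{\Phi_0}\cdot\nabla\Phi_j\big)\,dx=0 .
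\end{equation}
Regard the complex functions
$$
X^+=e^{i\pi/6}\,\overline{\Phi_0}\,\Phi_1,\qquad X(x)=X^+(x)+\overline{X^+(\bar x)}
$$
as real vector fields. The field $X^+$ is periodic and satisfies $X^+(\omega x)=\omega X^+(x)$. By \eqref{eq-schwarz} for the side $[0,b]$, it also satisfies $X^+(e^{i\pi/3}\bar x)=e^{i\pi/3}\overline{X^+(x)}$. Thus $X$ is covariant under all the reflections. Its components are
$$
\Re X=\Re\big(e^{i\pi/6}\,\overline{\Phi_0}\,(\Phi_1+\Phi_{-1})\big),\qquad \Im X=\Im\big(e^{i\pi/6}\,\overline{\Phi_0}\,D\big).
$$
On $\tau_0$, Lemmas \ref{lem-phase} and \ref{lem-rectangle} show that the first product has argument in $(-\frac\pi6,\frac\pi2)$, and the second in $(\frac\pi6,\frac{5\pi}6)$. So both components are positive, and \eqref{eq-positive} contradicts \eqref{eq-force}.

Now consider the structures with coefficients $1+s(\varepsilon-1)$ and $sV$. They are monotone for $0<s\le1$, so $\nu_0(s)-\nu_1(s)$ has a constant sign on this interval. At $s=0$ we have $\nu_j=|K|^2$ for all $j$, and the modes are sums of three plane waves with
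$$
|\Phi_j(x)|^2=\frac{F(x-jb)}{3|Y|},\qquad \sum_jF(x-jb)=9,\qquad -\Delta F=\Big(\frac{2\pi}h\Big)^2(F-3).
$$
Let $W=V-|K|^2\varepsilon$. First-order perturbation theory and the identity $\nu_1=\nu_{-1}$ give
$$
\nu_0'(0)-\nu_1'(0)=\frac1{2|Y|}\int_YW(F-3)\,dx=\frac{h^2}{8\pi^2|Y|}\int_YW\,\nabla\cdot(-\nabla F)\,dx .
$$
This is positive by \eqref{eq-F} and \eqref{eq-positive}. Hence $\nu_0>\nu_1$ at $s=1$. The remaining assertions follow from Theorems \ref{thm-dirac} and \ref{thm-nofold}. \qed

\section{Interface modes induced by the Dirac point}\label{sec-interface}

Let $\Lo$ be a mirror-symmetric honeycomb structure. Let $\tilde\varepsilon$ and $\tilde V$ be bounded real functions that are $\Lambda$-periodic, invariant under $R_0$, and odd under $x\mapsto-x$. Let $\chi$ be a bounded measurable real function with $\chi(t)=\operatorname{sgn}t$ for large $|t|$. The choice $\chi=\operatorname{sgn}$ gives a sharp interface. For small $\delta>0$, we denote by $\Lo_\delta$ the operator \eqref{eq-L} with $\varepsilon$ and $V$ replaced by
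$$
\varepsilon_\delta=\varepsilon+\delta\chi(\delta x_2)\tilde\varepsilon,\qquad V_\delta=V+\delta\chi(\delta x_2)\tilde V .
$$
For $s\in\R$, we consider $\Lo_\delta$ on the functions that satisfy
\begin{equation}\label{eq-cylinder}
\psi(x+1)=e^{i(4\pi/3+\delta s)}\psi(x),\qquad \psi\in L^2\big((0,1)\times\R\big).
\end{equation}
An eigenfunction in this space is called an interface mode.

\begin{thm}\label{thm-interface}
Let $\Lo$ be a monotone structure, or any mirror-symmetric honeycomb structure with $E^*<\nu_0$. Assume that $U=\tilde V-E^*\tilde\varepsilon$ does not change sign on the triangle $T$ and does not vanish almost everywhere. Then there is $\sigma\in\{1,-1\}$ with the following property. For every $s\in\R$ and all sufficiently small $\delta$, the operator $\Lo_\delta$ has an interface mode in the space \eqref{eq-cylinder}. Its eigenvalue lies in a gap of the essential spectrum and satisfies
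$$
E_\delta(s)=E^*+\sigma v s\,\delta+o(\delta),
$$
where $v>0$ is given by \eqref{eq-v}.
\end{thm}

\pf We choose the phases as in \eqref{eq-M}. By the symmetries of $U$, the matrix with entries $\int_YU\Phi_j\overline{\Phi_l}$, $j,l=\pm1$, equals $m\sigma_3$. Since $T\cup(-T)$ is a period cell,
$$
m=\int_TU\big(|\Phi_1|^2-|\Phi_{-1}|^2\big)\,dx,
$$
and $m\ne0$ by Lemma \ref{lem-rectangle}.

The essential spectrum of $\Lo_\delta$ is formed by the bands of the two periodic operators with $\chi\equiv\pm1$, restricted to the line $k=K+(\delta s,p_2)$. For small $p=k-K$, their first two bands are
$$
E^*\pm\big(v^2|p|^2+m^2\delta^2\big)^{1/2}+O(|p|^2+\delta^2).
$$
On the rest of the line, Theorem \ref{thm-nofold} keeps the bands at a fixed distance from $E^*$. Therefore
\begin{equation}\label{eq-gap}
\operatorname{dist}\big(E^*,\sigma_{ess}(\Lo_\delta)\big)\ge\delta\big((v^2s^2+m^2)^{1/2}-o(1)\big).
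\end{equation}

Consider the operator $\mathcal M=M(s,-i\partial_t)+m\chi(t)\sigma_3$ on $L^2(\R;\C^2)$. With the sign $\pm$ of \eqref{eq-M}, let $\sigma=\mp\operatorname{sgn}m$ and choose $w\ne0$ with $\sigma_1w=\sigma w$. A direct calculation shows that
$$
\alpha^0(t)=w\exp\Big(-\frac{|m|}v\int_0^t\chi\Big)\in H^1(\R;\C^2)
$$
is an eigenfunction of $\mathcal M$ with eigenvalue $e=\sigma vs$. Given $\epsilon>0$, we can thus choose $\alpha$ and $\zeta$ in $L^2(\R;\C^2)$, with smooth compactly supported Fourier transforms, such that
$$
\|\alpha\|=1,\qquad \|(\mathcal M-e)\alpha\|\le\epsilon,\qquad \|\chi\alpha-\zeta\|\le\epsilon .
$$

For a pair $\phi=(\phi_1,\phi_{-1})$ of bounded functions with quasi-momentum $K$, write
$$
[\alpha,\phi](x)=\delta^{1/2}e^{i\delta sx_1}\sum_{j=\pm1}\alpha_j(\delta x_2)\phi_j(x).
$$
Its norm in the space \eqref{eq-cylinder} is at most $C\|\alpha\|$. Let $\Phi=(\Phi_1,\Phi_{-1})$, and let $\phi_{\pm1}=\varepsilon^{-1}U\Phi_{\pm1}\mp m\Phi_{\pm1}$. The functions $\phi_{\pm1}$ are orthogonal to $\Phi_1$ and $\Phi_{-1}$.

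Let $\Pi$ be the spectral projection of $\Lo$, in the space \eqref{eq-cylinder}, for a small fixed neighborhood of $E^*$. The functions $[\alpha,\Phi]$ and $[\zeta,\phi]$ involve only quasi-momenta $K+O(\delta)$. Perturbation theory in each of these fibers gives, with errors in $L^2$,
$$
\Pi[\alpha,\Phi]=[\alpha,\Phi]+O(\delta),\qquad \Pi[\zeta,\phi]=O(\delta),
$$
$$
(\Lo-E^*)\Pi[\alpha,\Phi]=\delta\,[M(s,-i\partial_t)\alpha,\Phi]+O(\delta^2).
$$
Define
$$
\psi=\Pi[\alpha,\Phi]-\delta(\Lo-E^*)^{-1}(1-\Pi)[\zeta,\phi].
$$
This function lies in the common domain of $\Lo$ and $\Lo_\delta$. As $\delta\to0$, its norm tends to a positive constant independent of $\epsilon$. Moreover,
$$
\frac{\varepsilon_\delta}{\varepsilon}\,(\Lo_\delta-E^*-\delta e)\psi=\delta\,[(\mathcal M-e)\alpha,\Phi]+\delta\,[\chi\alpha-\zeta,\phi]+O(\delta^2).
$$
Since $\epsilon$ is arbitrary, $\Lo_\delta$ has spectrum within $o(\delta)$ of $E^*+\delta e$. As $|e|<(v^2s^2+m^2)^{1/2}$, the bound \eqref{eq-gap} shows that this spectrum consists of isolated eigenvalues. \qed

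\begin{rem}
For example, take a honeycomb array of disjoint dielectric rods of any radius and any contrast. Raise the permittivity of the rods of one sublattice by $\delta$, lower that of the other by $\delta$, and exchange the two sublattices across the line $x_2=0$. All hypotheses of Theorem \ref{thm-interface} are satisfied, so this structure carries TM interface modes for small $\delta$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Alessandrini} G. Alessandrini, Strong unique continuation for general elliptic equations in 2D, J. Math. Anal. Appl. 386 (2012), 669--676.

\bibitem{AN} G. Alessandrini and V. Nesi, Univalent $\sigma$-harmonic mappings, Arch. Ration. Mech. Anal. 158 (2001), 155--171.

\bibitem{AFHLY} H. Ammari, B. Fitzpatrick, E. O. Hiltunen, H. Lee and S. Yu, Honeycomb-lattice Minnaert bubbles, SIAM J. Math. Anal. 52 (2020), 5441--5466.

\bibitem{AQ} H. Ammari and J. Qiu, Robustness of valley-Hall interface modes against sharp bending, arXiv:2605.29485.

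\bibitem{BC} G. Berkolaiko and A. Comech, Symmetry and Dirac points in graphene spectrum, J. Spectr. Theory 8 (2018), 1099--1147.

\bibitem{CW} M. Cassier and M. I. Weinstein, High contrast elliptic operators in honeycomb structures, Multiscale Model. Simul. 19 (2021), 1784--1856.

\bibitem{Drouot} A. Drouot, Characterization of edge states in perturbed honeycomb structures, Pure Appl. Anal. 1 (2019), 385--445.

\bibitem{DW} A. Drouot and M. I. Weinstein, Edge states and the valley Hall effect, Adv. Math. 368 (2020), 107142.

\bibitem{FLW1} C. L. Fefferman, J. P. Lee-Thorp and M. I. Weinstein, Edge states in honeycomb structures, Ann. PDE 2 (2016), Article 12.

\bibitem{FLW2} C. L. Fefferman, J. P. Lee-Thorp and M. I. Weinstein, Honeycomb Schr\"odinger operators in the strong binding regime, Comm. Pure Appl. Math. 71 (2018), 1178--1270.

\bibitem{FW} C. L. Fefferman and M. I. Weinstein, Honeycomb lattice potentials and Dirac points, J. Amer. Math. Soc. 25 (2012), 1169--1220.

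\bibitem{Foster} R. M. Foster, The average impedance of an electrical network, in Reissner Anniversary Volume: Contributions to Applied Mechanics, J. W. Edwards, Ann Arbor, 1949, 333--340.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

\bibitem{Grushin} V. V. Grushin, Multiparameter perturbation theory of Fredholm operators applied to Bloch functions, Math. Notes 86 (2009), 767--774.

\bibitem{HR} F. D. M. Haldane and S. Raghu, Possible realization of directional optical waveguides in photonic crystals with broken time-reversal symmetry, Phys. Rev. Lett. 100 (2008), 013904.

\bibitem{HH} B. Helffer and T. Hoffmann-Ostenhof, Spectral theory for periodic Schr\"odinger operators with reflection symmetries, Comm. Math. Phys. 242 (2003), 501--529.

\bibitem{HHN} B. Helffer, T. Hoffmann-Ostenhof and N. Nadirashvili, Periodic Schr\"odinger operators and Aharonov--Bohm Hamiltonians, Mosc. Math. J. 3 (2003), 45--61.

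\bibitem{Kato} T. Kato, Perturbation Theory for Linear Operators, 2nd ed., Springer, 1976.

\bibitem{LWZ} J. P. Lee-Thorp, M. I. Weinstein and Y. Zhu, Elliptic operators with honeycomb symmetry: Dirac points, edge states and applications to photonic graphene, Arch. Ration. Mech. Anal. 232 (2019), 1--63.

\bibitem{LLQZ} W. Li, J. Lin, J. Qiu and H. Zhang, Mathematical theory for photonic Hall effect in honeycomb photonic crystals, arXiv:2512.24477.

\bibitem{LLZ} W. Li, J. Lin and H. Zhang, Dirac points for the honeycomb lattice with impenetrable obstacles, SIAM J. Appl. Math. 83 (2023), 1546--1571.

\bibitem{LZ} J. Lin and H. Zhang, Mathematical theory for topological photonic materials in one dimension, arXiv:2101.05966.

\bibitem{Montgomery} R. Montgomery, Isoholonomic problems and some applications, Comm. Math. Phys. 128 (1990), 565--592.

\bibitem{MT} F. Murat and L. Tartar, H-convergence, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 21--43.

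\bibitem{Ozawa} T. Ozawa et al., Topological photonics, Rev. Mod. Phys. 91 (2019), 015006.

\end{thebibliography}

\end{document}
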